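\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\hh}{\widehat h}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Sp}{\mathrm{Sp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Congruences on abelian varieties and a uniform Vojta-type theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The uniform Mordell--Lang theorem counts the points of a group of finite rank that lie on a subvariety of an abelian variety. We count, with the same uniformity, the points that are only \emph{congruent} to the subvariety modulo a large ideal. The subvariety is assumed to have codimension at least two. There are three steps.
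\begin{enumerate}[(1)]
\item A uniform bound for the congruences satisfied by points of small height (cf.\ \S\ref{sec small}).
\item The bigness of a line bundle on a high power of a blow-up of the abelian variety (cf.\ \S\ref{sec big}).
\item A uniform Vojta inequality for points of large height (cf.\ \S\ref{sec large}).
\end{enumerate}
They are combined in \S\ref{sec proof}.

\subsection{Uniform Vojta-type result}

Let $A$ be an abelian variety of dimension $g$ over $\Qb$, and let $L$ be a symmetric ample line bundle on $A$ with N\'eron--Tate height $\hh$. A \emph{coset} is a translate of an abelian subvariety. Gao--Ge--K\"uhne \cite[Thm.~1.1]{GGK} proved the following statement. If $X\subset A$ is an irreducible closed subvariety and $\Gamma\subset A(\Qb)$ is a subgroup of finite rank $r$, then $X\cap\Gamma$ is covered by at most $c(g,\deg_LX)^{1+r}$ cosets contained in $X$. For curves in their Jacobians this was a question of Mazur, answered by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh}. Yuan \cite{Yua} gave a second proof for curves, based on bigness on fiber powers.

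Let $Y\subset A$ be a non-empty closed subset and let $x\in A(\Qb)$. Take a number field $K$ over which these objects are defined and $A$ is semistable. At a finite place $v$, parameters $z_1,\dots,z_g$ of the formal group identify the kernel of reduction in $A(\overline K_v)$ with the open unit polydisc. Put $|x|_v=\max_i|z_i(x)|_v$ on this kernel and $|x|_v=1$ outside it. Define
$$
N_Y(x)=\sum_{v\nmid\infty}\frac{[K_v:\QQ_v]}{[K:\QQ]}\ \sup_{y\in Y(\overline K_v)}\big(-\log|x-y|_v\big).
$$
This does not depend on $K$. It measures the largest modulus for which $x$ is congruent to a point of $Y$, and it equals $+\infty$ on $Y$. Denote by $\mu(Y)$ the largest essential minimum of $\hh$ on an irreducible component of $Y$, and put
$$
H(A,Y)=\max\{1,\ h_\Fal(A),\ \mu(Y)\},
$$
where $h_\Fal$ is the stable Faltings height. Our main theorem is as follows.

\begin{thm}[proved in \S\ref{sec proof}]\label{main}
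Let $g\geq2$, $d\geq1$ and $\epsilon>0$. There are constants $c,\rho>0$, depending only on $(g,d,\epsilon)$, with the following property. Let $(A,L)$ be as above with $\deg_LA\leq d$. Let $Y\subset A$ be a closed subset of codimension at least $2$ with $\deg_LY\leq d$, and put $H=H(A,Y)$. Let $\Gamma\subset A(\Qb)$ be a subgroup of finite rank $r$. Consider the inequality
\begin{equation}\label{ineq}
N_Y(x)\geq\epsilon\max\{\hh(x),H\}.
\end{equation}
\begin{enumerate}[(1)]
\item Its solutions $x\in\Gamma$ lie in at most $c^{1+r}$ cosets different from $A$.
\item Its solutions $x\in A(\Qb)$ with $\hh(x-\gamma)\leq\rho\max\{\hh(x),H\}$ for some $\gamma\in\Gamma$ lie in at most $c^{1+r}$ proper closed subvarieties of $A$, each of degree at most $c$.
\end{enumerate}
\end{thm}

No bound is imposed on the degrees of the points over $\QQ$, and \eqref{ineq} has no additive constant. So the theorem has content even for torsion points. If $A$ is simple, part (1) bounds the number of solutions. For curves we get the following statement, in terms of the heights that occur in \cite[Thm.~1.1]{Yua}.

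\begin{cor}\label{curves}
Let $C$ be a smooth projective curve of genus $g\geq3$ over $\Qb$ with simple Jacobian $J$. Embed it in $J$ by a divisor class $\alpha$ of degree $1$. Then a subgroup of $J(\Qb)$ of rank $r$ has at most $c(g,\epsilon)^{1+r}$ points $x$ with
$$
N_{C-\alpha}(x)\geq\epsilon\max\big\{1,\ \hh(x),\ h_\Fal(J),\ \hh((2g-2)\alpha-\omega_C)\big\}.
$$
\end{cor}

The case $Y=\{0\}$ concerns greatest common divisors of integers.

\begin{cor}\label{eds}
Let $E_1,E_2$ be semistable elliptic curves over $\QQ$. Assume that the multiples of $P=(P_1,P_2)\in(E_1\times E_2)(\QQ)$ are Zariski dense. Let $D_{i,n}^2$ be the denominator of the abscissa of $nP_i$ on a minimal model. Then the number of $n\geq1$ with
$$
\log\gcd(D_{1,n},D_{2,n})\geq\epsilon\max\{1,\ n^2\hh(P),\ h_\Fal(E_1\times E_2)\}
$$
is bounded in terms of $\epsilon$ alone.
\end{cor}

\subsection{Heights of rational functions}

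There is a variant for Weil heights, which also takes the archimedean places into account. By a \emph{family with a pencil} we mean a quasi-projective scheme $S$ over $\Qb$ and an abelian scheme $\CA\subset\BP^n_S$ such that, on every fiber $A=\CA_s$,
\begin{enumerate}[(a)]
\item the line bundle $L=\CO(1)$ is symmetric;
\item the set $Y_f=A\cap\{X_0=X_1=0\}$ has codimension at least $2$.
\end{enumerate}
We write $f=(X_0:X_1)$ for the resulting rational map $A\dashrightarrow\BP^1$. We also fix a height $h_S\geq1$ given by a projective embedding of $S$.

\begin{thm}[proved in \S\ref{sec proof}]\label{main2}
Fix a family with a pencil and $\epsilon>0$. There is $c>0$ with the following property. For any $s\in S(\Qb)$ and any subgroup $\Gamma\subset\CA_s(\Qb)$ of rank $r$, the inequality
$$
h(f(x))\geq(1-\epsilon)\hh(x)-c\,h_S(s)
$$
holds for all $x\in\Gamma$ outside at most $c^{1+r}$ cosets different from $\CA_s$.
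\end{thm}

The difference $\hh(x)-h(f(x))$ is a height for the exceptional divisor of the blow-up along the base scheme of $f$. As Silverman \cite{Sil2} explained, Vojta's conjecture for blow-ups predicts that such a height is negligible on generic rational points. Thus Theorem \ref{main2} is to this case of Vojta's conjecture what the uniform Mordell--Lang theorem is to the theorem of Faltings.

For tori, inequalities of this type are due to Bugeaud--Corvaja--Zannier \cite{BCZ}, Corvaja--Zannier \cite{CZ} and Levin \cite{Lev}. For abelian varieties over complex function fields they are due to G.~Gao \cite{Gao}. Over number fields, the closest work is the recent preprint \cite{AS}, which treats blow-ups of abelian surfaces and Silverman's conjecture on elliptic divisibility sequences. It cites a preprint of OpenAI \cite{OAI} on Vojta's conjecture in general. We use neither work, and we claim no priority for the inequality on the rational points of one abelian variety. Vojta's conjecture in its usual form concerns points of bounded degree and has an unspecified additive constant, so it does not contain Theorem \ref{main}.

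Our results have the following limits. The constants are not computed. We do not treat proximity functions of divisors. The passage from subvarieties to cosets uses \cite{GGK}, so we do not reprove uniform Mordell--Lang. We also do not settle the two open problems discussed in \cite{Yua}, namely the relative Bogomolov conjecture and the nefness of the Gross--Schoen line bundle.

\subsection{Small points and large points}

For small points we prove an inequality with explicit dependence on its parameter.

\begin{thm}[proved in \S\ref{sec small}]\label{small}
Let $(A,L,Y)$ be as in Theorem \ref{main}. For every integer $q\geq2g$ there is an effective divisor of degree at most $Cq^2$ on $A$, outside which
$$
N_Y(x)\leq C\Big(q\,\hh(x)+\frac{H(A,Y)+\log q}{q}\Big).
$$
Here $C$ depends only on $(g,d)$.
\end{thm}

The reason is that vanishing to order $q$ along $Y$ imposes only a proportion $O(q^{-2})$ of conditions on the sections of $q^2L$. Counts of this kind are a standard source of bounds for gcds; see for example Barrios \cite{Bar}. After a translation, Theorem \ref{small} controls the solutions of \eqref{ineq} in any one dyadic range of heights. It remains to bound the number of ranges that occur.

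For this we follow Vojta and Faltings \cite{Fal2}. On $A^m$ consider the line bundle whose height is
$$
\sum_{i<j}\hh(s_ix_i-s_jx_j)+\sum_is_i^2\,\hh(x_i).
$$
We ask for vanishing to order $\kappa s_i^2$ along $Y$ in the $i$-th factor, separately for each $i$. Each factor costs a proportion $O(\kappa^2/m^2)$ of the sections. Hence $\kappa$ can be as large as we wish, provided $m$ is large. As the conditions are separate, the points $x_i$ need not be close to $Y$ at the same places.

With equal weights $s_i$, this is an analogue of the potential bigness of \cite[\S4.1]{Yua}, and we use it as in that paper. With rapidly decreasing weights, we feed it into a height inequality in the style of Bombieri \cite{Bom}, R\'emond \cite{Rem2} and Dill \cite{Dil}. The inequalities of \cite{Rem2,Dil} are for nef line bundles. Ours is only big, so we prove the version that we need.

\subsection{Notation}

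All varieties are over $\Qb$ unless stated otherwise. Tensor products of line bundles are written additively. The degree of a closed set is the sum of the degrees of its components. The symbol $\sum_v$ means the sum over the places of a sufficiently large number field $K$, with weights $[K_v:\QQ_v]/[K:\QQ]$.

We write $h$ for the Weil height of a projective point, of a polynomial, or of the Chow form of a projective variety. On $A(\Qb)\otimes\RR$ we use the Euclidean norm $|x|=\hh(x)^{1/2}$. The letter $C$ denotes constants that may change from line to line.

\section{Heights and local estimates}\label{sec prelim}

This section recalls the results that we quote, and proves the local estimates and the dimension count used later.

\subsection{Review on heights}\label{review}

\emph{Subvarieties.} Let $X,X'\subset\BP^n$ be irreducible. Up to factors depending only on $n$ and $\deg X$, the number $1+h(X)$ is comparable to $1$ plus the essential minimum of $h$ on $X$ \cite[Thm.~5.2]{Zha}. By the arithmetic B\'ezout theorem \cite{BGS}, the components of $X\cap X'$ have degree at most $C$ and height at most $C(1+h(X)+h(X'))$. Here $C$ depends only on $n$ and the degrees.

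\medskip\noindent
\emph{Siegel's lemma.} For a subspace $V\subset\Qb^N$, let $h(V)$ be its height, taken with Hermitian norms at infinity. If $V\neq0$, then it contains a vector $a\neq0$ with
$$
h(a)\leq h(V)/\dim V+\log N.
$$
See \cite[Lem.~4.7]{DP}. If $\ell$ is a nonzero linear form on $V$, with operator norms $\|\ell\|_v$, then $h(\ker\ell)=h(V)+\sum_v\log\|\ell\|_v$.

\medskip\noindent
\emph{The product theorem.} Let $G\neq0$ be a polynomial of multidegree $(D_1,\dots,D_m)$ on $\prod\BP^{n_i}$, where $m\geq2$. Its index at $z=(z_i)$ is the least value of $\sum|\alpha_i|/D_i$ over the multi-indices $(\alpha_1,\dots,\alpha_m)$ of its nonzero Taylor coefficients at $z$. Given $\sigma>0$, there is $C=C(m,n_1,\dots,n_m,\sigma)$ with the following property. If all $D_i/D_{i+1}\geq C$ and the index exceeds $\sigma$, then some $z_i$ lies on a hypersurface of degree at most $C$ and height at most $C(h(G)+D_1)/D_i$. See \cite[\S3]{Fal2} and \cite{Eve}.

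\medskip\noindent
\emph{Canonical metrics.} We rigidify $L$ and give it its canonical metrics. For a section $F$ of a multiple of $L$, we write $\|F\|_v$ for the supremum norm on $A(\overline K_v)$. On a fiber of a family with a pencil, put $B_v=\max_j\|X_j\|_v$. Then
\begin{equation}\label{tate}
|\hh(x)-h(x)|\leq C\,h_S(s),\qquad \sum_v\log B_v\leq C\,h_S(s),
\end{equation}
with $C$ depending only on the family. Both bounds come from Tate's limiting argument, applied at each place to the two generating systems $([2]^*X_j)$ and $(X_j^4)$ of $4L$. See \cite{MZ,Sil1}.

\begin{lem}\label{family}
Given $(g,d)$, there are a family with a pencil and a constant $C$ with the following property. For every $(A,L,Y)$ as in Theorem \ref{main}, there is $s\in S(\Qb)$ such that $A\simeq\CA_s$, the bundle $\CO(1)$ is $eL$ for some $e\leq C$, the set $Y$ lies in $Y_f$, and $h_S(s)\leq C\,H(A,Y)$.
\end{lem}

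\begin{proof}
There are finitely many polarization types. With theta structures, the varieties $A$ embedded by a fixed multiple of $L$ are therefore the fibers of one family of finite type \cite{Mum}. The moduli point has height at most $C\max\{1,h_\Fal(A)\}$ by \cite[\S3]{Fal1}.

By the first bound in \eqref{tate}, which does not involve the pencil, and by \cite{Zha}, the components of $Y$ have height at most $C\,H(A,Y)$. Their Chow forms give equations for $Y$ of one bounded degree and of height at most $C\,H(A,Y)$. Choose two linear combinations $f_0,f_1$ of these equations, with bounded integer coefficients, whose common zeros in $A$ have codimension $2$. Embed $A$ by $f_0,f_1$ and all monomials of the same degree. Adjoining the coefficients of $f_0,f_1$ to the parameters gives the family.
\end{proof}

Replacing $L$ by a bounded multiple does not affect Theorems \ref{main} and \ref{small}. So in their proofs we may assume that $e=1$.

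\subsection{Local estimates}

The space $\Lie(A)$ has a norm at every place. At a finite place it comes from the semistable model. At an infinite place it comes from the Riemann form of $L$. Let $e_1,\dots,e_g$ be a basis of $\Lie(A)$. If $F\in H^0(A,DL)$ vanishes to order at least $j$ at $y$, then its term of order $j$ is a form of degree $j$ on $\Lie(A)$ with values in $(DL)|_y$. We denote its coefficients in this basis by $F_\alpha(y)$, where $|\alpha|=j$.

\begin{lem}\label{local}
Assume that $F\in H^0(A,DL)$ vanishes to order at least $j$ at $y\in A(\overline K_v)$.
\begin{enumerate}[(1)]
\item If $v$ is finite, then $\|F(x)\|_v\leq|x-y|_v^j\,\|F\|_v$ for all $x\in A(\overline K_v)$.
\item We have $\|F_\alpha(y)\|_v\leq c_v\|F\|_v\max_i\|e_i\|_v^j$. Here $c_v=1$ if $v$ is finite, and $c_v=g^je^{\pi D}$ if $v$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be finite. Extend $K_v$ so that $y$ is rational, and let $\CG$ be the identity component of the N\'eron model. Let $M$ be the pull-back of $DL$ under translation by $y$. As $\CG$ is regular with irreducible special fiber, $M$ extends to $\CG$. For the same reason, a scalar multiple of the isomorphism $[2]^*M\simeq3M+[-1]^*M$ extends too.

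Let $u$ be the logarithm of the ratio of the canonical metric to the model metric. It is a bounded function on the integral points of $\CG$, and $u(2z)-3u(z)-u(-z)$ is constant. Looking at the even and odd parts, we see that $u$ is constant. Hence $DL$ has a frame of constant norm on the polydisc $|x-y|_v<1$. In this frame, suitably scaled, $F$ is a power series with coefficients bounded by $\|F\|_v$. This gives (1) and (2).

If $v$ is infinite, then $\|F(y+\exp z)\|_v=|\theta(z)|e^{-\pi D\|z\|_v^2/2}$ for an entire function $\theta$. Apply Cauchy's inequality on the polydisc of radius $1/(g\max_i\|e_i\|_v)$.
\end{proof}

\begin{lem}\label{compare}
Let $(A,L,Y)$ be embedded as in Lemma \ref{family}, and put $H=H(A,Y)$.
\begin{enumerate}[(1)]
\item For $x\notin Y_f$ we have $N_Y(x)\leq\hh(x)-h(f(x))+CH$.
\item There is a basis of $\Lie(A)$ with $\sum_v\log\max_i\|e_i\|_v\leq CH$.
\end{enumerate}
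\end{lem}

\begin{proof}
The number $\log B_v-\log\max\{\|X_0(x)\|_v,\|X_1(x)\|_v\}$ is non-negative at all places. At a finite place it is at least the local term of $N_Y(x)$, by Lemma \ref{local}(1). Its sum over $v$ is $\sum_v\log B_v+\hh(x)-h(f(x))$. This proves (1).

For (2), take a coordinate $X_l$ with $X_l(0)\neq0$. Choose a basis $\omega_1,\dots,\omega_g$ of the cotangent space at $0$ among the $d(X_j/X_l)$. Applying Lemma \ref{local}(2) to $X_j-(X_j/X_l)(0)X_l$, in an orthonormal basis at $v$, gives
$$
\|\omega_i\|_v\leq C_vB_v^2/\|X_l(0)\|_v^2.
$$
Here $C_v$ is bounded, and equals $1$ at finite places. So $\sum_v\log\max_i\|\omega_i\|_v\leq CH$. The dual basis satisfies
$$
\|e_i\|_v\leq\max_j\|\omega_j\|_v^{g-1}\big/\|\omega_1\wedge\dots\wedge\omega_g\|_v.
$$
Finally, $-\sum_v\log\|\omega_1\wedge\dots\wedge\omega_g\|_v$ differs from $h_\Fal(A)$ by a number depending only on $g$ and $\deg_LA$.
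\end{proof}

\subsection{A dimension count}

\begin{lem}\label{count}
Let $M,N$ be line bundles on a smooth projective variety. Let $f_0,f_1\in H^0(N)$ have common zeros in codimension at least $2$. Let $T,b\geq1$ be integers and let $\tau>T+1$. Assume that
$$
h^0(M-tN)=h^0(M)(1-t/\tau)^b\qquad\text{for }t=T,\ T+1.
$$
Then the subspace $\sum_{j=0}^Tf_0^jf_1^{T-j}H^0(M-TN)$ of $H^0(M)$ has codimension at most $(bT/\tau)^2h^0(M)$.
\end{lem}

\begin{proof}
The pair $(f_0,f_1)$ is locally a regular sequence or generates the unit ideal. Hence the kernel of the map $H^0(M-TN)^{T+1}\to H^0(M)$ is $H^0(M-(T+1)N)^T$. With $\phi(t)=h^0(M)(1-t/\tau)^b$, the codimension is
$$
\phi(0)-(T+1)\phi(T)+T\phi(T+1)=\tfrac12T(T+1)\phi''(\xi)
$$
for some $\xi\in[0,T+1]$. Now use $\phi''(\xi)\leq b^2h^0(M)/\tau^2$.
\end{proof}

\section{Small points}\label{sec small}

In this section we prove Theorem \ref{small}. We embed $(A,L,Y)$ as in Lemma \ref{family}, and put $H=H(A,Y)$ and $N=h^0(q^2L)$. All constants depend only on $(g,d)$.

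\medskip\noindent\emph{Step 1. A basis.}
The theta group of $q^2L\simeq[q]^*L$ acts irreducibly on $H^0(A,q^2L)$ \cite{Mum}. Each of its elements is a scalar multiple of an element of finite order. Elements of finite order preserve the canonical metrics. So there is a basis $F_1,\dots,F_N$ consisting of translates of $[q]^*X_0$, with $\|F_k\|_v\leq B_v$ for all $v$. We use it to identify $H^0(A,q^2L)$ with $\Qb^N$.

\medskip\noindent\emph{Step 2. The vanishing conditions.}
Let $V$ be the space of sections vanishing to order at least $q$ at every point of $Y$. As $Y\subset Y_f$, Lemma \ref{count} with $T=q$ and $\tau=q^2$ gives
$$
N-\dim V\leq g^2N/q^2\leq N/4.
$$

Let $V'$ be a subspace containing $V$ strictly. The points $y\in Y$ with $\hh(y)\leq2H$ are dense in $Y$. So at one of them, the least order of vanishing $j$ of an element of $V'$ is smaller than $q$. Take the basis of Lemma \ref{compare}(2). For some $|\alpha|=j$, the map $\ell:F\mapsto F_\alpha(y)$ is nonzero on $V'$, and it is zero on $V$. Trivialize $(q^2L)|_y$ to view it as a linear form. Then Lemma \ref{local}(2) gives
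$$
\sum_v\log\|\ell\|_v\leq q^2\hh(y)+\sum_v\log B_v+CqH+Cq^2+\log N\leq Cq^2H.
$$
Starting from the whole space and passing to the kernel $N-\dim V$ times, we obtain $h(V)\leq CNH$.

\medskip\noindent\emph{Step 3. The product formula.}
By Siegel's lemma, $V$ contains a section $F\neq0$ with
$$
\sum_v\log\|F\|_v\leq C(H+\log q).
$$
If $F(x)\neq0$, then Lemma \ref{local}(1) gives
$$
-q^2\hh(x)=\sum_v\log\|F(x)\|_v\leq C(H+\log q)-qN_Y(x).
$$
So the divisor of $F$ has the required property. \qed

\section{Bigness on powers of a blow-up}\label{sec big}

In this section and the next, we fix a family with a pencil, of relative dimension $g$, and a number $\epsilon\in(0,1)$. A point $x$ of a fiber $A$ is called \emph{exceptional} if
$$
x\notin Y_f\qquad\text{and}\qquad h(f(x))\leq(1-\epsilon)\hh(x).
$$
In \S\ref{bundle} we construct a big line bundle with negative height on tuples of nearly proportional exceptional points. In \S\ref{equal} we apply it with equal weights.

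\subsection{The line bundle}\label{bundle}

For positive integers $s_1,\dots,s_m$, define line bundles on $A^m$ by
$$
Q^\pm=\sum_{i<j}(s_ip_i\pm s_jp_j)^*L,\qquad L_i=p_i^*L,
$$
where the $p_i$ are the projections. The parallelogram law gives
\begin{equation}\label{par}
Q^++Q^-=2(m-1)\sum_is_i^2L_i.
\end{equation}

For the rest of this section, fix integers $\kappa\geq3/\epsilon$ and $m\geq8g^2\kappa^2$. Let $B\subset A$ be an abelian subvariety of dimension $b\geq1$. Let $Z_1,\dots,Z_m$ be translates of $B$ such that each $Y_f\cap Z_i$ is empty or has codimension at least $2$ in $Z_i$. Let $W_i\subset Z_i\times\BP^1$ be the closure of the graph of $f$, with its Segre embedding, and put $W=\prod W_i$.

The hyperplane class of $W_i$ is $L_i+N_i$, where $N_i$ is the pull-back of $\CO_{\BP^1}(1)$. The ideal $(X_0,X_1)$ defines a Cartier divisor $E_i$ on $W_i$, of class $L_i-N_i$. Put
$$
M_0=Q^-+\sum_is_i^2L_i,\qquad M=M_0-\kappa\sum_is_i^2E_i.
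$$

\begin{prop}\label{big}
The line bundle $M$ on $W$ satisfies $\vol(M)\geq\frac12\prod_is_i^{2b}$.
\end{prop}

\begin{proof}
A positive definite symmetric integer matrix $G$ of size $m$ defines an ample class on $B^m$. By Riemann--Roch, every line bundle in this class has $h^0=h^0(L|_B)^m(\det G)^b$.

Identify $\prod Z_i$ with $B^m$ by a translation. Then $M_0$ has the class of the matrix $(s_is_jG_{ij})$, where $G=(m+1)I-U$ and $U$ has all entries equal to $1$. We have $G^{-1}=(I+U)/(m+1)$, with diagonal entries $2/(m+1)$. So for $k\geq1$,
$$
h^0(kM_0-tL_i)=h^0(kM_0)(1-t/\tau_i)^b\qquad\text{for }0\leq t<\tau_i:=\tfrac12(m+1)ks_i^2.
$$

Apply Lemma \ref{count} with $T_i=k\kappa s_i^2$. The sections of $kM_0$ that lie in the $T_i$-th power of the ideal $p_i^*(X_0,X_1)$ form a subspace of codimension at most
$$
\frac{4g^2\kappa^2}{(m+1)^2}\,h^0(kM_0)\leq\frac1{2m}\,h^0(kM_0).
$$
The intersection of these $m$ subspaces has dimension at least $\frac12h^0(kM_0)$. On $W$, its elements are divisible by each $T_iE_i$. As these divisors come from different factors, the elements are divisible by their sum. Thus
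$$
h^0(W,kM)\geq\tfrac12h^0(kM_0)\geq\tfrac12k^{mb}\prod_is_i^{2b}.\qedhere
$$
\end{proof}

We now write $M$ as a difference. Put $a=2m+\kappa-1$ and $d_i=as_i^2$. By \eqref{par},
$$
\sum_id_i(L_i+N_i)-M=Q^++\sum_is_i^2\big(2\kappa L_i+(a-\kappa)N_i\big).
$$
The right side is $u^*\CO(1)$ for a morphism $u:W\to\BP^J$. Namely, $u$ is the Segre product of the points $s_ix_i+s_jx_j$ of $\BP^n$ and of the indicated coordinatewise powers of the $x_i$ and the $f(x_i)$. The number $J$ depends only on $m$ and $n$.

For $x_i\in Z_i\setminus Y_f$, let $w_i=(x_i,f(x_i))$ and $w=(w_i)$. By \eqref{tate}, the number $\sum d_ih(w_i)-h(u(w))$ equals
$$
\sum_{i<j}|s_ix_i-s_jx_j|^2+\sum_is_i^2\big((1-\kappa)|x_i|^2+\kappa h(f(x_i))\big)+O\Big(h_S(s)\sum_is_i^2\Big).
$$
If all $x_i$ are exceptional, then $\kappa\epsilon\geq3$ gives
\begin{equation}\label{negative}
\sum_id_ih(w_i)-h(u(w))\leq\sum_{i<j}|s_ix_i-s_jx_j|^2-2\sum_i|s_ix_i|^2+C\,h_S(s)\sum_is_i^2.
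\end{equation}

\subsection{Consequence on points of comparable height}\label{equal}

The next result is needed only for Theorem \ref{main2}. Its proof is modeled on \cite[Thm.~4.2]{Yua}.

\begin{prop}\label{ball}
There is $c>0$ with the following property. Let $s\in S(\Qb)$ and $T\geq c\,h_S(s)$. Let $\Sigma$ be a set of exceptional points of $\CA_s$ with $|x|^2\geq T$ and $|x-x'|^2\leq T/m$ for all $x,x'\in\Sigma$. Then $\Sigma$ lies in a proper closed subset of $\CA_s$ of degree at most $c$.
\end{prop}

\begin{proof}
By noetherian induction, we may assume that $S$ is integral and replace it by a non-empty open subset. Take $s_i=1$ and $Z_i=A$. The proof of Proposition \ref{big} also applies to the generic fiber. So there $kM$ has a nonzero section $F$ for large $k$.

For large $k$, the products $P_j=Fu_j^k$ are given by polynomials. After shrinking $S$, their coefficients are regular on $S$, and on every fiber the $P_j$ are not all zero. At a point $w$ where they do not all vanish, $(P_j(w))_j=(u_j(w)^k)_j$ in $\BP^J$. Hence at such a point
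$$
\sum_id_ih(w_i)-h(u(w))\geq-C\,h_S(s).
$$
On $\Sigma^m$, the left side is at most $-mT+C\,h_S(s)$ by \eqref{negative}. So all $P_j$ vanish on $\Sigma^m$ if $c$ is large.

Substituting the Segre coordinates, we get a form $P$ of bounded multidegree which vanishes on $\Sigma^m$ but not on $A^m$. Let $i$ be the least index such that $P$ vanishes on $\Sigma^i\times A^{m-i}$. Choose a point of $\Sigma^{i-1}\times A^{m-i+1}$ where $P\neq0$, and fix all its entries except the $i$-th. This gives a form that vanishes on $\Sigma$ but not on $A$.
\end{proof}

\section{Large points}\label{sec large}

In \S\ref{abstract} we prove a height inequality for big line bundles on products. In \S\ref{chains} we use it to show that exceptional points with a common direction cannot form a long chain of rapidly increasing heights.

\subsection{A height inequality for big line bundles}\label{abstract}

\begin{thm}\label{vojta}
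Given $\Delta\geq2$ and $\delta>0$, there is $C>0$ with the following property. Let $2\leq m\leq\Delta$ and $n,J\leq\Delta$. Let $W_1,\dots,W_m\subset\BP^n$ be irreducible, of dimensions $n_i\geq1$ and degrees at most $\Delta$. Let $u:W=\prod W_i\to\BP^J$ be a morphism. Let $d_1,\dots,d_m$ be positive integers with $d_i/d_{i+1}\geq C$, and let $\mu\geq d_1$. Assume that
\begin{enumerate}[(i)]
\item $M=\CO(d_1,\dots,d_m)-u^*\CO(1)$ has volume at least $\Delta^{-1}\prod d_i^{n_i}$;
\item the points $y$ with $\sum d_ih(y_i)+h(u(y))\leq\mu$ are Zariski dense in $W$.
\end{enumerate}
Then every $w=(w_i)\in W(\Qb)$ satisfies one of the following:
\begin{enumerate}[(a)]
\item $h(u(w))\leq(1+\delta)\sum d_ih(w_i)+C\mu$;
\item some $w_i$ lies on a hypersurface which does not contain $W_i$, and which has degree at most $C$ and height at most $C\mu/d_i$.
\end{enumerate}
\end{thm}

\begin{proof}
In the first three steps, the constants depend only on $\Delta$. By (ii) and \S\ref{review}, we have $1+h(W_i)\leq C\mu/d_i$.

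\medskip\noindent\emph{Step 1. Local coordinates.}
Make a linear change of coordinates with bounded integer entries in each factor, so that $\pi_i=(X_0:\dots:X_{n_i})$ is a finite morphism on $W_i$. For $l>n_i$, the coordinate $X_l$ satisfies on $W_i$ an irreducible homogeneous equation $R_{il}(X_0,\dots,X_{n_i},X_l)=0$, monic in $X_l$. It has degree at most $\Delta$ and height at most $C\mu/d_i$.

The form $X_0\prod_l\partial R_{il}/\partial X_l$ is not identically zero on $W_i$. If it vanishes at $w_i$, then (b) holds. So assume that this happens for no $i$. Then $\pi_i$ is \'etale at $w_i$, and we use the affine coordinates of $\pi_i$ as local coordinates.

Apply the implicit function theorem to the $R_{il}$ at each place. It gives numbers $a_{i,v}\geq1$ with
$$
\sum_v\log a_{i,v}\leq C\big(h(w_i)+\mu/d_i\big)
$$
and the following property. The Taylor series of the $X_l/X_0$ at $w_i$ converge on the polydisc of radius $1/a_{i,v}$, and there they differ from their values at $w_i$ by at most $1$.

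\medskip\noindent\emph{Step 2. An auxiliary section.}
Let $k$ be large. Then $H^0(W,\CO(kd_1,\dots,kd_m))$ has a basis of at most $C\prod(kd_i)^{n_i}$ monomials. Let $u_0,\dots,u_J$ be the sections defining $u$. The map $F\mapsto(P_j)=(Fu_j^k)$ identifies $H^0(W,kM)$ with the space of tuples satisfying $P_ju_l^k=P_lu_j^k$ for all $j,l$. By (i), we can choose $k$ so that this space has dimension at least $C^{-1}\prod(kd_i)^{n_i}$.

It suffices to impose the equations at the points $y$ in (ii). Each of them is then a linear equation of height at most $k\mu$ in the coefficients of the $P_j$. The number of unknowns is at most $C$ times the dimension of the solution space. So Siegel's lemma gives $F\neq0$ whose tuple $P=(P_j)$ satisfies $h(P)\leq Ck\mu$.

Let $\sigma$ be the least value of $\sum|\alpha_i|/(kd_i)$ over the nonzero Taylor coefficients of $F$ at $w$. Let $\alpha$ attain this value.

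\medskip\noindent\emph{Step 3. Small index.}
By the minimality of $\alpha$, the $\alpha$-th Taylor coefficients of the dehomogenized $P_j$ form a nonzero vector proportional to $(u_j(w)^k)_j$. Estimate them by Cauchy's inequality on the polydiscs of Step 1, and sum over the places. This gives
\begin{align*}
k\,h(u(w))&\leq h(P)+k\sum_id_i\big(h(w_i)+C\big)+\sum_i|\alpha_i|\sum_v\log a_{i,v}\\
&\leq k(1+C_1\sigma)\sum_id_ih(w_i)+Ck(1+\sigma)\mu,
\end{align*}
where $C_1$ depends only on $\Delta$. So (a) holds if $\sigma\leq\delta/C_1$.

\medskip\noindent\emph{Step 4. Large index.}
Assume that $\sigma>\delta/C_1$. Take $j$ with $P_j\neq0$, and let $G$ be the norm of $P_j$ under $\pi=\prod\pi_i$. It is a nonzero polynomial of multidegree $(ekd_i)_i$, where $e=\deg\pi\leq\Delta^m$.

On the unit polydisc, the roots of the monic equations $R_{il}$ are bounded in terms of their coefficients. This bounds all conjugates of $P_j$ there, and gives $h(G)\leq Ck\mu$. By the characteristic polynomial of $P_j$, the quotient $G/P_j$ is regular at $w$. Hence the index of $G$ at $\pi(w)$ is at least $\sigma/e$. The product theorem puts some $\pi_i(w_i)$ on a hypersurface of degree at most $C$ and height at most $C\mu/d_i$. This gives (b).
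\end{proof}

\subsection{Chains of exceptional points}\label{chains}

Let $B$ be an abelian subvariety of a fiber $A$. Denote by $\Sp(B)$ the union of the translates $Z$ of $B$ such that $Y_f\cap Z$ is non-empty and has codimension at most $1$ in $Z$. It is closed, by semicontinuity of the fiber dimension of $Y_f\to A/B$. It is different from $A$, because $\dim Y_f\leq g-2$. Note that $\Sp(0)=Y_f$.

Let $\Sp_\nu$ be the union of the $\Sp(B)$ with $\deg B\leq\nu$. The number of such $B$ is bounded in terms of $\nu$ and the family \cite[Prop.~4.1]{Rem1}, and the pairs $(A,B)$ vary in a family of finite type. So $\Sp_\nu$ is a proper closed subset of $A$, with degree bounded independently of the fiber.

We also use the endomorphism $\psi_B=e_B-\mathrm{Nm}_B$ of $A$, where $e_B$ is the exponent of $L|_B$ and $\mathrm{Nm}_B$ is the norm endomorphism \cite[\S5.3]{BL}. The identity component of its kernel is $B$, and $e_Bx-\psi_Bx\in B$ for all $x$. Moreover, $\psi_B/e_B$ is an orthogonal projection of $A(\Qb)\otimes\RR$. The integer $e_B$ is bounded in terms of $\deg B$.

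\begin{thm}\label{chain}
There is an integer $\nu\geq2$, depending only on the family and on $\epsilon$, with the following property. No fiber $\CA_s$ has exceptional points $x_1,\dots,x_\nu$ outside $\Sp_\nu$ such that, for all $i,j$,
$$
\hh(x_1)\geq\nu\,h_S(s),\qquad \hh(x_{i+1})\geq\nu\,\hh(x_i),\qquad
\Big|\frac{x_i}{|x_i|}-\frac{x_j}{|x_j|}\Big|\leq\frac1\nu.
$$
\end{thm}

\begin{proof}
Suppose that such points exist for every $\nu$. Fix a non-principal ultrafilter on the set of integers $\nu$. All objects below depend on $\nu$. Statements about them, the word ``bounded'' and the symbol $o(\cdot)$ are understood along the ultrafilter. For each fixed $i\geq1$ we then have a point $x_i$. With $t_i=\hh(x_i)$, we have $h_S(s)=o(t_1)$ and $t_i=o(t_{i+1})$. The unit vectors $x_i/|x_i|$ agree up to $o(1)$.

\medskip\noindent\emph{Step 1. Minimal subvarieties.}
Call an irreducible subvariety of $A$ \emph{$i$-low} if it has bounded degree and height $o(t_i)$. By \S\ref{review}, the second condition can be replaced by the condition that the essential minimum of $\hh$ is $o(t_i)$. Components of an intersection of two $i$-low subvarieties are $i$-low, and $A$ itself is $i$-low.

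Let $Z_i$ be an $i$-low subvariety of least dimension through $x_i$. It is contained in every $i$-low subvariety through $x_i$. Its dimension is positive, since the point $x_i$ is not $i$-low.

Among the abelian subvarieties $B$ of bounded degree with $|\psi_Bx_1|=o(|x_1|)$, choose one of least dimension. As the directions agree, $|\psi_Bx_i|=o(|x_i|)$ for every $i$. The coset $x_i+B$ contains a point $z$ with $e_Bz=\psi_Bx_i$, and the torsion translates of $z$ in the coset are dense. So the coset is $i$-low, and $Z_i\subset x_i+B$.

\medskip\noindent\emph{Step 2. The case that $Z_i=x_i+B$ for infinitely many $i$.}
Take $\kappa$ and $m$ as in \S\ref{bundle}. Choose $m$ such indices, and renumber them as $1,\dots,m$. Since $x_i\notin\Sp(B)$, the construction of \S\ref{bundle} applies to the $Z_i$. Put
$$
R=\nu|x_m|,\qquad s_i=\lfloor R/|x_i|\rfloor.
$$
Then $|s_ix_i|=R(1+o(1))$ and $|s_ix_i-s_jx_j|=o(R)$. The ratios $d_i/d_{i+1}$ tend to infinity.

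Apply Theorem \ref{vojta} to $W$, $u$ and $w_i=(x_i,f(x_i))$. Condition (i) holds with a bounded $\Delta$, by Proposition \ref{big}. Each $Z_i$ has a dense set of points of height $o(t_i)$. By \eqref{tate}, condition (ii) therefore holds with $\mu=o(R^2)$, and we may assume that $\mu\geq d_1$.

As $\mu/d_i=o(t_i)$, alternative (b) would give an $i$-low subvariety through $x_i$ that is smaller than $Z_i$. So (a) holds for every fixed $\delta>0$. Since $\sum d_ih(w_i)=O(R^2)$, we get
$$
\sum_id_ih(w_i)-h(u(w))\geq-o(R^2).
$$
By \eqref{negative}, the left side is at most $-(2m+o(1))R^2$. This is a contradiction.

\medskip\noindent\emph{Step 3. Removing the common stabilizer.}
Now assume that $Z_i\neq x_i+B$ for all large $i$. The identity component $B_i$ of the stabilizer of $Z_i$ has bounded degree, and $B_i\subsetneq B$. For dimension reasons, the identity component of $\bigcap_{i\geq j}B_i$ is that of a finite intersection. It increases with $j$, so for large $j$ it is a fixed $B'\subsetneq B$. We discard finitely many indices, so that $B'\subset B_i$ for all $i$.

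Put $\psi=\psi_{B'}$, $w_i=\psi(x_i)$ and $W_i=\psi(Z_i)$. By the choice of $B$, the ratios $|w_i|/|x_i|$ have a common positive limit. So the unit vectors $w_i/|w_i|$ again agree up to $o(1)$.

The variety $W_i$ is $i$-low, and hence it is not the point $w_i$. No smaller $i$-low subvariety $W'\subsetneq W_i$ passes through $w_i$. Indeed, the components of $\psi^{-1}(W')$ would be $i$-low, and one of them would contain $x_i$ but not $Z_i$. The identity component of the stabilizer of $W_i$ is $\psi(B_i)$. It follows that no subvariety of positive dimension through $0$ stabilizes $W_i$ for all large $i$.

We claim that there are finitely many indices, which we renumber as $1,\dots,m$, such that the map
\begin{equation}\label{diff}
W=\prod_{i=1}^mW_i\longrightarrow A^{m(m-1)/2},\qquad(z_i)\longmapsto(z_i-z_j)_{i<j}
\end{equation}
is generically finite onto its image. Its fiber through $(z_i)$ is isomorphic to $\bigcap_i(W_i-z_i)$. Suppose that this intersection has a component $F$ of positive dimension through $0$. There is a larger index $j$ such that $F$ does not stabilize $W_j$. Then $F\not\subset W_j-z_j$ for some $z_j\in W_j$, and we add this index and this point. All degrees stay bounded, so after finitely many steps $0$ is an isolated point of the intersection. This proves the claim.

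\medskip\noindent\emph{Step 4. The inequality of Faltings.}
Put $R=\nu|w_m|$, $s_i=\lfloor R/|w_i|\rfloor$ and $L'=\sum s_i^2L_i$. Let $n_i=\dim W_i$ and $e=\sum n_i$. Multiplication by $(s_1,\dots,s_m)$ on $A^m$ multiplies the homology class of $W$ by $\prod s_i^{2n_i}$. By the generic finiteness of \eqref{diff}, this gives
$$
(Q^-)^e\cdot W\geq\prod_is_i^{2n_i},\qquad(Q^-)^{e-1}\cdot L'\cdot W\leq C\prod_is_i^{2n_i}.
$$
Siu's inequality states that $\vol(P-P')\geq P^e-eP^{e-1}P'$ for nef line bundles $P,P'$. So for a bounded integer $\Lambda$, the line bundle $M=\Lambda Q^--L'$ has volume at least $\prod s_i^{2n_i}$ on $W$.

Put $d_i=2(m-1)\Lambda s_i^2$. By \eqref{par}, we have $\sum d_iL_i-M=\Lambda Q^++L'$. This is $u^*\CO(1)$ for a Segre product $u$ of coordinatewise powers, as in \S\ref{bundle}. Theorem \ref{vojta} applies with $\mu=o(R^2)$, and Step 3 excludes alternative (b). As in Step 2, we get $\sum d_ih(w_i)-h(u(w))\geq-o(R^2)$. But by \eqref{tate},
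$$
\sum_id_ih(w_i)-h(u(w))=\Lambda\sum_{i<j}|s_iw_i-s_jw_j|^2-\sum_i|s_iw_i|^2+o(R^2).
$$
The right side is $-(m+o(1))R^2$. This contradiction proves the theorem.
\end{proof}

\section{The uniform Vojta-type theorem}\label{sec proof}

It remains to assemble the results above by a covering argument.

\subsection{Proof of Theorem \ref{main}}

Part (1) follows from part (2) by applying \cite[Thm.~1.1]{GGK} to each subvariety. For part (2), embed $(A,L,Y)$ as in Lemma \ref{family}. We may assume that $\epsilon<1$. Let $\Sigma$ be the set of solutions in (2), where $\rho\in(0,1)$ is still to be chosen. For $T=2^jH$ with $j\geq0$, put
$$
\Sigma_T=\{x\in\Sigma:\ T\leq\max\{\hh(x),H\}<2T\}.
$$

\medskip\noindent\emph{Step 1. One range of heights.}
Every point of $\Sigma_T$ is within $\sqrt{2\rho T}$ of the ball of radius $\sqrt{2T}$ in $\Gamma\otimes\RR$. That ball is covered by at most $(3/\sqrt\rho)^r$ balls of radius $\sqrt{2\rho T}$. So $\Sigma_T$ is a union of at most $(3/\sqrt\rho)^r$ pieces, on each of which $\hh(x-x')\leq32\rho T$.

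Fix a piece and a point $x_0$ in it. We have $H(A,Y-x_0)\leq6T$ and $N_Y(x)=N_{Y-x_0}(x-x_0)$. Apply Theorem \ref{small} to $Y-x_0$. Outside a divisor of degree at most $Cq^2$, the points of the piece satisfy
$$
N_Y(x)\leq C\Big(32q\rho+\frac{6+\log q}{q}\Big)T.
$$
Choose $q$ large and then $\rho$ small, so that the right side is less than $\epsilon T$. Then the whole piece lies in the divisor.

\medskip\noindent\emph{Step 2. The number of ranges.}
Let $\nu$ be given by Theorem \ref{chain} for $\epsilon/2$. We require also that $4\sqrt\rho\leq1/\nu$. By Lemma \ref{compare}(1), there is $C_0\geq1$ with the following property. Every $x\in\Sigma\setminus\Sp_\nu$ with $\hh(x)\geq C_0H$ is exceptional for $\epsilon/2$, and has $\hh(x)\geq\nu h_S(s)$.

For these points, $x/|x|$ is within $\sqrt\rho$ of the unit ball of $\Gamma\otimes\RR$. So they fall into at most $(3/\sqrt\rho)^r$ classes, in each of which the unit vectors differ by at most $1/\nu$. A class meets at most $\nu(2+\log_2\nu)$ of the sets $\Sigma_T$, since otherwise it would contain a chain excluded by Theorem \ref{chain}. The points with $\hh(x)<C_0H$ lie in a bounded number of the $\Sigma_T$.

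Hence $\Sigma\setminus\Sp_\nu$ meets at most $C^{1+r}$ of the sets $\Sigma_T$. The degree of $\Sp_\nu$ is bounded. Together with Step 1, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{main2}}

Assume that $\epsilon<1$, and put $H=h_S(s)$. Let $\Sigma$ be the set of $x\in\Gamma\setminus Y_f$ that violate the inequality. These points are exceptional, and they satisfy $\hh(x)\geq cH$ because $h(f(x))\geq0$.

Repeat the preceding proof with $c$ large and $32\rho\leq1/m$. In Step 1, use Proposition \ref{ball} in place of Theorem \ref{small}. In Step 2, apply Theorem \ref{chain} directly to the points of $\Sigma$. So $\Sigma\cup Y_f$ lies in at most $C^{1+r}$ proper subvarieties of bounded degree. We conclude by \cite[Thm.~1.1]{GGK}. \qed

\subsection{Proof of the corollaries}

For Corollary \ref{curves}, let $L$ be a symmetric line bundle in the class of twice a theta divisor. The degrees of $J$ and of $Y=C-\alpha$ depend only on $g$. By \cite[Thm.~2.9(2)]{Yua}, the canonical height of $Y$ is a linear combination of the normalized admissible self-intersection of $\omega_C$ and of $\hh((2g-2)\alpha-\omega_C)$. Its coefficients depend only on $g$. The first term is at most $c(g)\max\{1,h_\Fal(J)\}$ by \cite[Thm.~1.4]{Yua}. So Zhang's inequality gives
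$$
H(J,Y)\leq c(g)\max\{1,\ h_\Fal(J),\ \hh((2g-2)\alpha-\omega_C)\}.
$$
Now apply Theorem \ref{main}(1). As $J$ is simple, the cosets are points.

For Corollary \ref{eds}, take $A=E_1\times E_2$ with its product polarization, $Y=\{0\}$ and $\Gamma=\ZZ P$. By semistability, the formal groups of the minimal models are the ones used to define $N_Y$. Hence $N_Y(nP)=\log\gcd(D_{1,n},D_{2,n})$. A coset different from $A$ contains at most one multiple of $P$, since $\ZZ P$ is Zariski dense. So the result follows from Theorem \ref{main}(1) with $r=1$. \qed

\begin{thebibliography}{Rem2}

\bibitem[AS]{AS} \emph{A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences}, arXiv:2612.27652.

\bibitem[Bar]{Bar} B. Barrios, \emph{An upper bound for the generalized greatest common divisor of rational points}, arXiv:2411.06050.

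\bibitem[BCZ]{BCZ} Y. Bugeaud, P. Corvaja, U. Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003).

\bibitem[BGS]{BGS} J.-B. Bost, H. Gillet, C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).

\bibitem[BL]{BL} C. Birkenhake, H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[Bom]{Bom} E. Bombieri, \emph{The Mordell conjecture revisited}, Ann. Scuola Norm. Sup. Pisa 17 (1990).

\bibitem[CZ]{CZ} P. Corvaja, U. Zannier, \emph{A lower bound for the height of a rational function at $S$-unit points}, Monatsh. Math. 144 (2005).

\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao, P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[Dil]{Dil} G. Dill, \emph{Generalized Vojta--R\'emond inequality}, arXiv:1811.07784.

\bibitem[DP]{DP} S. David, P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa 28 (1999).

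\bibitem[Eve]{Eve} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995).

\bibitem[Fal1]{Fal1} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[Fal2]{Fal2} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).

\bibitem[Gao]{Gao} G. Gao, \emph{GCD and ABC inequalities for abelian varieties over function fields}, arXiv:2610.20379.

\bibitem[GGK]{GGK} Z. Gao, T. Ge, L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem[Kuh]{Kuh} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[Lev]{Lev} A. Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. 215 (2019).

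\bibitem[Mum]{Mum} D. Mumford, \emph{On the equations defining abelian varieties I, II}, Invent. Math. 1 (1966) and 3 (1967).

\bibitem[MZ]{MZ} Yu. Manin, Yu. Zarhin, \emph{Height on families of abelian varieties}, Mat. Sb. 89 (1972).

\bibitem[OAI]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026 (as cited in \cite{AS}).

\bibitem[Rem1]{Rem1} G. R\'emond, \emph{D\'ecompte dans une conjecture de Lang}, Invent. Math. 142 (2000).

\bibitem[Rem2]{Rem2} G. R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France 133 (2005).

\bibitem[Sil1]{Sil1} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem[Sil2]{Sil2} J. H. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005).

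\bibitem[Yua]{Yua} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem[Zha]{Zha} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
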